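\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\ii}{\mathrm i}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\Sos}{\operatorname{Sos}}
\newcommand{\GL}{\operatorname{GL}}
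\newcommand{\vol}{\operatorname{vol}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}

\title{\bfseries On the Periods of Nonnegative Forms\\ That Are Not Sums of Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To every positive nonsingular ternary sextic or quaternary quartic we attach eleven periods $p_0,\ldots,p_{10}$ of its K3 surface. We prove that the form is a sum of squares if and only if $p_0\leqslant p_1+\cdots+p_{10}$. In each of Hilbert's two minimal cases, the forms that are not sums of squares therefore correspond to a single ideal polytope in hyperbolic $10$-space. For sextics we compute the exact share of the invariant volume that they occupy. We also prove that every nonnegative quaternary quartic becomes a sum of squares after multiplication by one quadratic form, which answers a question of Pasechnik.
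\end{abstract}

\section{Introduction}

A sum of squares of real polynomials is nonnegative, and much of real algebra grew out of the failure of the converse. Hilbert found in 1888 that it first fails for ternary sextics and for quaternary quartics \cite{Hilbert}. Five years later he showed that a nonnegative ternary sextic becomes a sum of squares after multiplication by a quadratic form \cite{Hilbert93}. By Artin's solution of Hilbert's 17th problem, some multiplier exists for every nonnegative form \cite{Artin}. These theorems do not say which forms need a multiplier. We give an explicit answer in Hilbert's two minimal cases.

Let $H_{n,2d}$ be the space of real forms of degree $2d$ in $n$ variables. In the whole paper,
\[
 (n,d)=(3,3)\quad\text{or}\quad(n,d)=(4,2),\qquad
 \kappa=n-2,\qquad m=\dim H_{n,2d}.
\]
Let $\Pos$ and $\Sos$ be the closed convex cones of nonnegative forms and of sums of squares in $H_{n,2d}$, and put
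\[
 E=\Pos\setminus\Sos .
\]
A form is \emph{positive} if it is positive on $\R^n\setminus\{0\}$, and \emph{nonsingular} if it defines a smooth complex projective hypersurface. We write $\cP$ for the set of positive nonsingular forms. It is enough to understand these. Indeed, for any $f\in\Pos$ the forms $f+\eps\sum_i x_i^{2d}$ lie in $\cP$ for all small $\eps>0$, and $f$ is a sum of squares exactly when all of them are.

Blekherman showed that $\Sos$ is cut out of $\Pos$ by an infinite family of inequalities coming from Cayley--Bacharach relations, and that a positive form on the boundary of $\Sos$ is a sum of $n$ squares \cite{Blekherman}. Blekherman, Hauenstein, Ottem, Ranestad and Sturmfels then identified the Zariski closure of this part of the boundary as a Noether--Lefschetz divisor of K3 surfaces, of degree $83200$ for sextics and $38475$ for quartics \cite{BHORS}. This is the closest predecessor of the present paper. It does not determine which real sheets of the divisor bound $\Sos$, or which regions between the sheets belong to $E$. Noether--Lefschetz loci also govern sums of three squares of rational functions, by work of Colliot-Th\'el\`ene and Benoist \cite{CT,Benoist}. Recently Illmer and Netzer began the study of the global shape of $E$ \cite{IN}. They proved that it is connected and not contractible, and that in the two minimal cases it can be deformed into the set of its members with ten zeros.

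We show that $E$ becomes polyhedral in suitable transcendental coordinates, where it is described by one linear inequality. We know of no earlier criterion of this kind. The method rests on the Torelli theorem for K3 surfaces, and we make no claim about other values of $(n,d)$.

To define the coordinates, attach to $f\in\cP$ the complex surface
\[
 X_f=\{w^2+f=0\}\subseteq\mathbb P(1,1,1,3)\quad(n=3),\qquad
 X_f=\{f=0\}\subseteq\CP^3\quad(n=4).
\]
It is a K3 surface, and complex conjugation $\sigma$ acts on it without fixed points. It carries a holomorphic two-form $\omega_f$, given in the chart $x_n=1$ by $dx_1\wedge dx_2/w$ and by $dx_1\wedge dx_2/\partial_3f$, respectively. We identify $H_2(X_f;\Z)$ with $H^2(X_f;\Z)$ and write $h$ for the class of $\cO(1)$, so that $h^2=2\kappa$. A \emph{frame} is a tuple $(e_0,\ldots,e_{10})$ of pairwise orthogonal integral classes with
\[
 \sigma e_j=-e_j,\qquad e_j\cdot h=0,\qquad
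 e_0^2=2\kappa,\qquad e_1^2=\cdots=e_{10}^2=-2.
\]
Its \emph{periods} are the real numbers $p_j=-\ii\int_{e_j}\omega_f$. The frame is \emph{reduced} if
\begin{equation}\label{eq:reduced}
\begin{gathered}
 p_1\geqslant\cdots\geqslant p_{10}\geqslant0,\qquad p_0\geqslant\kappa p_1,\\
 p_0\geqslant p_1+\cdots+p_n,\qquad d\,p_0\geqslant p_1+\cdots+p_{10}.
\end{gathered}
\end{equation}
Reduced frames exist, and they all have the same periods (Proposition~\ref{prop:reduced}). We call $(p_0,\ldots,p_{10})$ the \emph{period vector} of $f$. A linear change of variables only multiplies it by a positive number.

\begin{theorem}\label{thm:main}
Let $f$ be a positive nonsingular ternary sextic or quaternary quartic, with period vector $(p_0,\ldots,p_{10})$.
\begin{enumerate}
\item The form $f$ is a sum of squares if and only if
\begin{equation}\label{eq:criterion}
 p_0\leqslant p_1+\cdots+p_{10}.
\end{equation}
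\item Equality holds in \eqref{eq:criterion} if and only if $f$ lies on the boundary of $\Sos$.
\item The form $f$ is a sum of $n$ squares if and only if there are odd integers $a_0,\ldots,a_{10}$ with
\[
 a_0p_0+\cdots+a_{10}p_{10}=0,\qquad
 a_1^2+\cdots+a_{10}^2=\kappa a_0^2+10-\kappa .
\]
\end{enumerate}
\end{theorem}

A sum of fewer than $n$ squares is singular, and every member of $\Sos$ is a sum of $n+1$ squares \cite[Theorems~4.1 and~4.2]{Scheiderer}. So the period vector also determines the least number of squares.

The second theorem gives the global picture. Periods identify $\cP/\GL_n(\R)$ with an open subset of full measure in a finite-volume quotient $(\HH^9\times\HH^{10})/\Gamma$ of a product of real hyperbolic spaces. This is a case of Nikulin's theory of real K3 surfaces \cite{Nikulin}, recalled in Section~\ref{sec:period}. Realize $\HH^{10}$ as the Klein ball, with coordinates $\sqrt\kappa\,p_j/p_0$. Let $\Pi$ be the interior of the ideal polytope whose vertices are the coordinate permutations of
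\[
 (\pm1,0,\ldots,0)\quad(n=3),\qquad
 \tfrac1{\sqrt2}(\pm1,\pm1,0,\ldots,0)\quad(n=4).
\]
These are the regular cross-polytope and the root polytope of type $D_{10}$.

\begin{theorem}\label{thm:shape}
The following assertions hold.
\begin{enumerate}
\item A form in $\cP$ fails to be a sum of squares if and only if its class in $(\HH^9\times\HH^{10})/\Gamma$ lies in the image of $\HH^9\times\Pi$.
\item Every vector that satisfies all inequalities \eqref{eq:reduced} strictly is a period vector.
\item The ternary sextics that are not sums of squares occupy the fraction
\[
 \frac1{40\pi^5}\sum_{k\geqslant0}\frac{b_k}{12\cdot14\cdots(10+2k)}\approx2.15\cdot10^{-4}
\]
of the total volume, where $\sum_k b_kt^k=\bigl(\sum_{j\geqslant0}(2j-1)!!\,t^j\bigr)^{10}$ and empty products equal $1$.
\end{enumerate}
\end{theorem}

The same tools give the counterpart for quartics of Hilbert's 1893 theorem. Pasechnik proved that a product of two quadratic forms always works as a multiplier, and left open whether one is enough \cite{Pasechnik}.

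\begin{theorem}\label{thm:multiplier}
For every nonnegative quaternary quartic $f$ there is a nonzero nonnegative quadratic form $q$ such that $qf$ is a sum of squares.
\end{theorem}

Sections 2--4 set up the tools, Sections 5 and 6 prove the first two theorems, and Section 7 proves the third and carries the criterion over to quartics on a quadric surface.

\section{Convex geometry and forms with ten nodes}

The set $\interior E$ consists of the positive forms that are not sums of squares, and it is nonempty by Hilbert's theorem. We first note that singular forms disconnect nothing.

\begin{lemma}\label{lem:codim}
If $V$ is a connected open set of positive forms, then $V\cap\cP$ is open, path-connected and dense in $V$.
\end{lemma}
\begin{proof}
The singular points of a positive form are not real. Being singular at a given nonreal point, and hence at its conjugate, imposes $2n$ independent real linear conditions, because $2d\geqslant3$. The point depends on $2n-2$ real parameters. Thus the singular forms make up a closed semialgebraic subset of $V$ of codimension at least two.
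\end{proof}

Call $r\in\Pos$ \emph{ten-nodal} if the complex hypersurface $r=0$ has exactly ten singular points, all of them real and with positive definite Hessian in an affine chart. These are then the only real zeros of $r$.

We use the remainder map of Illmer and Netzer, without their normalization \cite[Theorems~2.2, 2.3 and~6.1]{IN}. It is a semialgebraic map $R\colon\interior E\to E$ whose nonempty fibers have dimension ten. The difference $f-R(f)$ is a positive sum of squares. The form $R(f)$ has exactly ten real projective zeros, and no nonzero form of degree $d$ vanishes at all of them. We need to know in addition that $R(f)$ is generically ten-nodal.

\begin{proposition}\label{prop:nodal}
For all $f$ in a dense subset of $\interior E$, the form $R(f)$ is ten-nodal. The closure of every connected component of $\interior E$ contains a ten-nodal form.
\end{proposition}
\begin{proof}
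Let $T$ be the semialgebraic set of forms in the image of $R$ that are not ten-nodal. We show that $\dim T\leqslant m-11$. Then $\dim R^{-1}(T)\leqslant m-1$, which gives the first assertion.

By semialgebraic choice and stratification \cite{BCR}, $T$ is a finite union of smooth semialgebraic manifolds of two kinds. On one of the first kind, each form has a nonreal singular point that depends smoothly on the form. On one of the second kind, each form has a real zero with degenerate Hessian. Let $r_t$ be a smooth curve in one of these manifolds, with derivative $\dot r$ at $t=0$, and let $z_1,\ldots,z_{10}\in\R^n$ represent the real zeros of $r_0$. Since $r_t(z_j)\geqslant0$ for both signs of $t$,
\begin{equation}\label{eq:tangent}
 \dot r(z_1)=\cdots=\dot r(z_{10})=0.
\end{equation}
There is one more condition. In the first case let $\zeta_t$ be the nonreal singular point. Differentiating $r_t(\zeta_t)=0$ gives $\dot r(\zeta_0)=0$. In the second case there are an index $j$ and a real vector $\xi\notin\R z_j$ with $r_0(z_j+s\xi)=O(s^3)$, and nonnegativity improves this to $O(s^4)$. Hence
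\[
 0\leqslant r_t(z_j+s\xi)=ts\,\partial_\xi\dot r(z_j)+O(s^4+|t|s^2+t^2),
\]
and the choice $t=\pm s^2$ gives $\partial_\xi\dot r(z_j)=0$.

It remains to check independence. The space of forms of degree $d$ has dimension ten, so it has a basis with $q_i(z_j)=\delta_{ij}$. The squares $q_i^2$ show that the conditions \eqref{eq:tangent} are independent. If $q$ is a real form of degree $d$ with $q(z_j)=0$, then $q_jq$ satisfies \eqref{eq:tangent}. In the first case choose $j$ and $q$ with $q_j(\zeta_0)q(\zeta_0)\ne0$. In the second choose $q$ with $\partial_\xi q(z_j)\neq0$. Then $q_jq$ violates the additional condition, so all tangent spaces have dimension at most $m-11$.

Finally, every component of $\interior E$ contains a form $f$ for which $r=R(f)$ is ten-nodal. The forms $r+t(f-r)$ with $0<t\leqslant1$ are positive, and none is a sum of squares because $f$ is not. They lie in the given component and converge to $r$.
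\end{proof}

\section{Quaternionic line bundles and sums of squares}

In this section $X$ is a complex K3 surface with a fixed-point-free antiholomorphic involution $\sigma$. Let $\Lambda=H^2(X;\Z)$, and let $\Lambda_\pm$ be the sublattices on which $\sigma$ acts by $\pm1$. We use the following results of Nikulin \cite[Sections~3.6 and~3.10]{Nikulin}.
\begin{enumerate}[label=\textup{(N\arabic*)}]
\item An antiholomorphic involution of a K3 surface has no fixed points if and only if $\Lambda_+\cong U(2)\oplus E_8(2)$. This lattice has signature $(1,9)$, and all its squares are divisible by $4$.
\item In this case $\Lambda_-$ is even of signature $(2,10)$, its discriminant group is $(\Z/2)^{10}$, and all vectors of its dual lattice have integral squares. These properties determine $\Lambda_-$.
\item Every isometry of $\Lambda_-$ extends to an isometry of $\Lambda$ commuting with $\sigma$.
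\end{enumerate}
Let $N\subseteq\Lambda_-$ be generated by the vectors whose square is congruent to $2$ modulo $4$. The coordinates in the next lemma are a version of Allcock's description of the same lattice, which also occurs for Enriques surfaces \cite{Allcock}.

\begin{lemma}\label{lem:lattice}
The lattice $N$ has the following properties.
\begin{enumerate}
\item It has an orthogonal basis $h_1,h_2,e_1,\ldots,e_{10}$ with $h_i^2=2$ and $e_j^2=-2$. In any such basis, $\Lambda_-\setminus N$ consists of the vectors with all coordinates in $\Z+\frac12$.
\item Let $h,e_1,\ldots,e_{10}\in\Lambda_-$ be pairwise orthogonal, with $h^2=2\kappa$ and $e_j^2=-2$. Then there is a class $e_0$, unique up to sign, that completes the $e_j$ to a frame. For either sign, the $e_j$ extend to a basis as in \textup{(i)} with
\[
 (h,e_0)=(h_1,h_2)\quad(n=3),\qquad (h,e_0)=(h_1+h_2,\,h_1-h_2)\quad(n=4).
\]
\end{enumerate}
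\end{lemma}
\begin{proof}
Equip $\Z^{12}\cup(\Z+\frac12)^{12}$ with the quadratic form $2(y_1^2+y_2^2-y_3^2-\cdots-y_{12}^2)$. Odd squares are $1$ modulo $8$, so the vectors in the second part have squares divisible by $4$. The lattice is therefore even, and its determinant is $2^{10}$. Its dual consists of the vectors $y/2$, where $y\in\Z^{12}$ has even coordinate sum. These have integral squares, and their doubles lie in the lattice. By (N2) the lattice is isomorphic to $\Lambda_-$, and $N$ corresponds to $\Z^{12}$.

After dividing the form by two, $N$ is unimodular, and $\Lambda_-\setminus N$ consists of the halves of its characteristic vectors. In any orthonormal basis, a vector is characteristic exactly when all its coordinates are odd. This proves (i).

In (ii), the $e_j$ lie in $N$ and span a unimodular sublattice for the halved form. Its orthogonal complement in $N$ is unimodular and positive definite of rank two, so it has an orthonormal basis $h_1,h_2$. By (i), every vector of $\Lambda_-$ orthogonal to all $e_j$ lies in $\Z h_1+\Z h_2$. The vectors of square $2$ in this lattice are $\pm h_i$, and those of square $4$ are $\pm h_1\pm h_2$. The assertion follows after changing the signs and the order of $h_1,h_2$.
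\end{proof}

A \emph{real}, respectively \emph{quaternionic}, structure on a complex line bundle over $X$ is a fiberwise antilinear lift $J$ of $\sigma$ with $J^2=1$, respectively $J^2=-1$. For algebraic bundles the sign is the usual obstruction in the Brauer group of $\R$, whose role for sums of three squares is known from \cite{CT,Benoist}. Here it can be read off from the lattice.

\begin{lemma}\label{lem:type}
A smooth line bundle with Chern class $u\in\Lambda_-$ has a real structure if $u\in N$ and a quaternionic structure if $u\notin N$, and never both. If the bundle is holomorphic, the structure can be chosen antiholomorphic.
\end{lemma}
\begin{proof}
\textit{The sign is a character of $\Lambda_-$.}
Call the bundle $\cL$. Since $\sigma u=-u$, we have $\sigma^*\overline{\cL}\cong\cL$, so an antilinear lift $J$ exists. As $X$ is simply connected, $J^2$ is multiplication by $e^\theta$ for a smooth function $\theta\colon X\to\C$. Because $J$ commutes with $J^2$,
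\[
 \theta-\overline{\theta\circ\sigma}=2\pi\ii\nu
\]
for an integer $\nu$, whose parity does not depend on the choice of $\theta$. Every other lift is of the form $J\circ e^\psi$. This adds $\psi+\overline{\psi\circ\sigma}$ to $\theta$ and leaves $\nu$ unchanged. For $\psi=-\theta/2$ the new lift has square $(-1)^\nu$. So exactly one of the two structures exists, and tensor products show that $u\mapsto(-1)^\nu$ is a homomorphism. If $\cL$ is holomorphic, then so is $\sigma^*\overline{\cL}$, and holomorphic line bundles on $X$ are determined by their Chern classes. Hence $J$ can be chosen antiholomorphic. Its square is then a real constant, which we rescale to $\pm1$.

\textit{The character is trivial on $N$.}
Suppose that $\cL$ is quaternionic. Choose invariant Hermitian metrics on $X$ and $\cL$ and an invariant unitary connection. The operator $\bar\partial+\bar\partial^*$ on $\cL$-valued $(0,*)$-forms commutes with an antilinear map of square $-1$. Its index from even to odd forms is therefore even. This index is $2+u^2/2$ \cite{AS}, so $4$ divides $u^2$. Thus all generators of $N$ are real.

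\textit{The character is nontrivial.}
A quaternionic structure on $\C^4$ induces an involution of $\CP^3$, which acts by $-1$ on $\pi_2(\CP^3)=\Z$, and a quaternionic structure on the tautological bundle. It suffices to find an equivariant map $X\to\CP^3$, that is, a section of the associated $\CP^3$-bundle over $Y=X/\sigma$. Since $\pi_1(\CP^3)=\pi_3(\CP^3)=0$, the only obstruction lies in $H^3(Y;\Z^-)$, where $\Z^-$ is the nontrivial local system. Now $Y$ is a closed oriented four-manifold with fundamental group $\Z/2$, so
\[
 H^3(Y;\Z^-)\cong H_1(Y;\Z^-)\cong H_1(\Z/2;\Z^-)=0.
\]
As $N$ has index two, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:four}
Let $\mathcal M$ be a holomorphic line bundle on $X$ with an antiholomorphic real structure and Chern class $v$. Suppose that $u\in\Lambda_-\setminus N$, and that $u$ and $v-u$ are classes of effective divisors. Then $\mathcal M$ has real holomorphic sections $s_1,\ldots,s_4$, not all zero, with $s_1^2+\cdots+s_4^2=0$.
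\end{lemma}
\begin{proof}
The line bundle $\cL$ of class $u$ is quaternionic by Lemma~\ref{lem:type}, and $\mathcal M\otimes\cL^{-1}$ inherits a quaternionic structure. Choose nonzero sections $s$ and $t$ of these two bundles. Write $s^*=J\circ s\circ\sigma$ for the conjugate of a section, so that $s^{**}=-s$ and $t^{**}=-t$. The sections $A=st$ and $B=st^*$ of $\mathcal M$ satisfy
\[
 AA^*+BB^*=st\,s^*t^*-st^*\,s^*t=0.
\]
Take the real and imaginary parts of $A$ and $B$.
\end{proof}

By Riemann--Roch, an algebraic class $u$ is effective if $u^2\geqslant-2$ and $u$ has positive degree on some nef class. We can now prove a real refinement of the Noether--Lefschetz description in \cite[Theorem~1]{BHORS}. Note that $d\,h^2=2n$ in both cases.

\begin{proposition}\label{prop:nsquares}
A form $f\in\cP$ is a sum of $n$ squares if and only if $X_f$ carries a class $u\in\Lambda_-\setminus N$ with $u^2=0$, $u\cdot h=n$ and $u\cdot\omega_f=0$.
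\end{proposition}
\begin{proof}
Such a class is algebraic by the Lefschetz theorem on $(1,1)$-classes. Both $u$ and $dh-u$ have square zero and degree $n$, so they are effective. Lemma~\ref{lem:four} gives a nontrivial relation $\sum s_i^2=0$ among real sections of $\cO(d)$.

For $n=4$, the $s_i$ are real quadratic forms. The nonzero quartic $\sum s_i^2$ vanishes on $X_f$, so it is a positive multiple of $f$. For $n=3$, write $s_i=q_i+\lambda_iw$ with real cubics $q_i$ and $\lambda\in\R^4$. The relation says that
\[
 \sum q_i^2=\|\lambda\|^2f,\qquad\sum\lambda_iq_i=0.
\]
Here $\lambda\neq0$, because not all $s_i$ vanish. After an orthogonal transformation of the $s_i$, only $\lambda_4$ is nonzero. Then $q_4=0$, and $f$ is a sum of three squares.

Conversely, let $f=q_1^2+\cdots+q_n^2$, and put $q_4=w$ if $n=3$. The $q_i$ have no common complex zero on $X_f$, since $f$ is nonsingular. They define a real morphism from $X_f$ to the quadric $y_1^2+\cdots+y_4^2=0$. Over $\R$ this quadric is a product of two conics without real points, and the line bundle of degree one on such a conic is quaternionic. Let $u$ and $u'$ be the classes of the two pullbacks. Then $u\in\Lambda_-\setminus N$ by Lemma~\ref{lem:type}. Moreover $u^2=u'^2=0$ and $u+u'=dh$, which gives $u\cdot h=n$.
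\end{proof}

\section{The period map}\label{sec:period}

For $f\in\cP$, write the class of $\omega_f$ as $\omega_++\ii\omega_-$ with $\omega_\pm$ real. Since $\sigma^*\omega_f=\overline{\omega_f}$, we have $\omega_\pm\in\Lambda_\pm\otimes\R$. Also $\omega_+^2=\omega_-^2$ and $\omega_-\cdot h=0$. The periods of a frame are $p_j=e_j\cdot\omega_-$, and expanding $\omega_-$ in the frame gives
\begin{equation}\label{eq:norm}
 \frac{p_0^2}{\kappa}-\sum_{j=1}^{10}p_j^2=2\omega_-^2=\int_{X_f}\omega_f\wedge\overline{\omega_f}>0.
\end{equation}
Frames arise from the vanishing cycles of ten-nodal forms.

\begin{lemma}\label{lem:vanishing}
Let $r$ be ten-nodal and $\eps>0$. Every $f\in\cP$ sufficiently close to $r$ has a frame with $|p_j|<\eps|p_0|$ for $j=1,\ldots,10$.
\end{lemma}
\begin{proof}
Apply the holomorphic Morse lemma with parameters at a node of $X_r$. It gives local coordinates, compatible with conjugation and depending continuously on $f$, in which $X_f$ has the equation
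\[
 y_1^2+y_2^2+y_3^2=-\tau(f).
\]
Here $\tau(f)>0$ because $X_f$ has no real points, and $\tau(f)\to0$ as $f\to r$. The points with purely imaginary coordinates form a vanishing sphere, of self-intersection $-2$. Conjugation acts on it as the antipodal map and so reverses its orientation. The ten spheres are disjoint, and they miss a hyperplane section that avoids the nodes. By Lemma~\ref{lem:lattice}, their classes $e_1,\ldots,e_{10}$ extend to a frame.

Near a node, $\omega_f$ is a uniformly bounded multiple of $dy_1\wedge dy_2/y_3$, so the period of the sphere is $O(\sqrt{\tau(f)})$. The integral in \eqref{eq:norm} stays bounded away from zero, since its integrand is positive and converges near a smooth point of $X_r$. Hence so does $|p_0|$.
\end{proof}

Since $\cP$ is connected, all triples $(H^2(X_f;\Z),h,\sigma)$ are isomorphic to one triple $(\Lambda,h,\sigma)$, which has frames by Proposition~\ref{prop:nodal} and Lemma~\ref{lem:vanishing}. Let $\Gamma$ be its automorphism group, and let $M$ be the orthogonal complement of $h$ in $N$. By Lemma~\ref{lem:lattice}, the frames are exactly the orthogonal bases of $M$ with squares $2\kappa,-2,\ldots,-2$. The same lemma shows that a linear map fixing $h$ and carrying one frame to another preserves $\Lambda_-$. By (N3),
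\begin{equation}\label{eq:transitive}
 \Gamma\text{ acts transitively on the set of frames.}
\end{equation}
Let $\HH^9$ and $\HH^{10}$ be the hyperbolic spaces of positive lines in $\Lambda_+\otimes\R$ and in $M\otimes\R$.

\begin{proposition}\label{prop:reduced}
For every $y\in M\otimes\R$ with $y^2>0$ there is a frame for which the numbers $p_j=e_j\cdot y$ satisfy \eqref{eq:reduced}. These numbers are determined by $y$ and depend continuously on it.
\end{proposition}
\begin{proof}
Up to a factor, $M$ carries the form $\kappa y_0^2-y_1^2-\cdots-y_{10}^2$. Vinberg determined its integral isometry group for $\kappa=1$ and $\kappa=2$ \cite{Vinberg}. The reflections generate a subgroup with a fundamental polyhedron $C\subseteq\HH^{10}$ of finite volume. Its simple roots are
\[
 e_j-e_{j+1}\ \ (1\leqslant j\leqslant9),\quad e_{10},\quad
 e_0-e_1-\cdots-e_n,\quad d\,e_0-e_1-\cdots-e_{10},
\]
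together with $e_0-2e_1$ if $\kappa=2$. Neither Coxeter diagram has a symmetry, so this subgroup and $-1$ generate all isometries. The inequalities defining $C$ are \eqref{eq:reduced}, of which $p_0\geqslant\kappa p_1$ is redundant for $\kappa=1$. Every orbit of a discrete reflection group meets the closed fundamental polyhedron exactly once, and the resulting projection onto the polyhedron is continuous.
\end{proof}

We next describe the real period space. The argument is the standard one of \cite[Section~3.10]{Nikulin}; see \cite{DI,Josi} for its use for real nodal quartics and sextics. Put
\[
 \cB=\{u\in\Lambda\mid u^2=-2,\ u\cdot h=0\}\ \cup\
 \{u\in\Lambda\mid n=4,\ u^2=0,\ u\cdot h=2\}.
\]
By a \emph{model} we mean a complex double plane branched along a smooth sextic if $n=3$, and a smooth complex quartic surface if $n=4$. We need three classical facts \cite{SaintDonat,Huybrechts}.
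\begin{enumerate}[label=\textup{(T\arabic*)}]
\item Let $\omega\in\Lambda\otimes\C$ satisfy $\omega\cdot h=\omega^2=0$ and $\omega\cdot\overline\omega>0$. Then $\omega$ spans $H^{2,0}$ of some model, under an isometry of its second cohomology with $\Lambda$ respecting $h$, if and only if $\omega$ is orthogonal to no member of $\cB$.
\item An isometry between the second cohomology lattices of two models that respects $h$ and $H^{2,0}$ is induced by a unique isomorphism.
\item The local period map, from nonsingular complex forms to lines $\C\omega$ as in (T1), is a holomorphic submersion.
\end{enumerate}
Define
\[
 W=\bigl\{([x],[y])\in\HH^9\times\HH^{10}\bigm|\text{no }u\in\cB\text{ is orthogonal to both }x\text{ and }y\bigr\}.
\]
The loci removed here form a locally finite family, because the projections of the members of $\cB$ to $h^\perp$ lie in a lattice and have bounded square. A \emph{marking} of $f\in\cP$ is an isomorphism of its triple with $(\Lambda,h,\sigma)$. Marked forms make up a covering space of $\cP$.

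\begin{proposition}\label{prop:torelli}
The map sending a marked form to $([\omega_+],[\omega_-])$ is continuous and open, and its image is $W$. Two marked forms with the same image differ by a real linear change of variables. Consequently $\cP/\GL_n(\R)\cong W/\Gamma$.
\end{proposition}
\begin{proof}
The image lies in $W$ by (T1). The lines $\C(x+\ii y)$ with $x\in\Lambda_+\otimes\R$, $y\in M\otimes\R$ and $x^2=y^2>0$ form a real locus of the complex period domain, which covers $\HH^9\times\HH^{10}$ twice. The differential in (T3) is the complexification of the differential of the real period map. So the latter map is a submersion, and in particular open.

Suppose that two marked forms have the same image. The element $-\sigma\in\Gamma$ interchanges $\C(x+\ii y)$ and $\C(x-\ii y)$. After changing one marking, we may therefore assume that the two lines $H^{2,0}$ agree. By (T2) the surfaces are isomorphic, and by uniqueness the isomorphism commutes with conjugation. It thus comes from a real projective transformation. The two positive forms then agree up to a positive factor, which can be absorbed in the change of variables.

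Finally, take a point of $W$, with representatives satisfying $x^2=y^2$. Let $X$ be the model given by (T1) for $\omega=x+\ii y$. The conjugate surface $\overline X$ is a model with polarization $-h$ and period $\overline\omega$. Applying (T2) to $X$ and $\overline X$ shows that the lattice involution $\sigma$ is induced by an antiholomorphic map of $X$. This map is an involution by uniqueness, and it has no fixed points by (N1). Since $h\in N$, Lemma~\ref{lem:type} gives a real structure on $\cO(1)$. Choosing real generators of its ring of sections, we obtain an equation $w^2+f=0$ or $f=0$ for $X$, with $f$ real. As $X$ has no real points, $f$ is positive, after a possible change of sign if $n=4$.
\end{proof}

\section{The sum-of-squares criterion}

A \emph{wall} is a hyperplane $\{[y]\in\HH^{10}\mid u\cdot y=0\}$, where $u\in\Lambda_-$ is of one of the following types:
\begin{enumerate}[label=\textup{(\alph*)}]
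\item $u^2=-2$ and $u\cdot h=0$;
\item $n=4$, $u^2=0$ and $u\cdot h=2$;
\item $u\notin N$, $u^2=0$ and $u\cdot h=n$.
\end{enumerate}
For $f\in\cP$, the point $[\omega_-]$ lies on no wall of type (a) or (b), by Proposition~\ref{prop:torelli}. By Proposition~\ref{prop:nsquares}, it lies on a wall of type (c) exactly when $f$ is a sum of $n$ squares.

A frame gives affine coordinates $t_j=p_j/p_0$, in which $\HH^{10}$ is the ball $\kappa\sum t_j^2<1$. It determines the open polytope
\[
 \Delta=\bigl\{t\in\R^{10}\bigm| 0<t_j<1/\kappa\ \text{ for all }j,\ \ t_1+\cdots+t_{10}<1\bigr\}\subseteq\HH^{10}.
\]
There are infinitely many walls, and the main point is that none of them enters $\Delta$.

\begin{lemma}\label{lem:chamber}
For every frame, $\Delta$ is a connected component of the complement of the walls.
\end{lemma}
\begin{proof}
Use the basis of Lemma~\ref{lem:lattice}(ii). The facets of $\Delta$ lie on walls. Indeed, $t_j=0$ is the wall of $e_j$, and for $n=4$ the hyperplane $t_j=\frac12$ is the wall of $h_1-e_j$. For $n=3$ the conditions $t_j<1$ are redundant. The hyperplane $\sum t_j=1$ is the wall of the class
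\begin{equation}\label{eq:facet}
 \tfrac12\bigl(dh+e_0-e_1-\cdots-e_{10}\bigr)=\tfrac12\bigl(3h_1+h_2-e_1-\cdots-e_{10}\bigr),
\end{equation}
which is of type (c).

Now take an arbitrary wall. According to its type, put $v=u$, $v=2u-h$ or $v=2u-dh$. Then $v\in M$, say $v=\sum_{j=0}^{10}a_je_j$, and the wall has the equation $a_0+\sum_{j\geqslant1}a_jt_j=0$. Computing $v^2$ gives
\begin{equation}\label{eq:wall}
 a_1^2+\cdots+a_{10}^2=\kappa a_0^2+
 \begin{cases}
 1&\text{for type (a)},\\
 2&\text{for type (b)},\\
 10-\kappa&\text{for type (c)}.
 \end{cases}
\end{equation}
Let $S$ be the sum of the $\kappa$ largest of the numbers $|a_1|,\ldots,|a_{10}|$. On $\Delta$ we have $|\sum_{j\geqslant1}a_jt_j|<S/\kappa$. Hence the wall misses $\Delta$ whenever $S\leqslant\kappa|a_0|$.

For type (c), all $a_j$ are odd by Lemma~\ref{lem:lattice}(i). The $10-\kappa$ smallest terms on the left of \eqref{eq:wall} therefore add up to at least $10-\kappa$, and the $\kappa$ largest add up to at most $\kappa a_0^2$. The Cauchy--Schwarz inequality gives $S\leqslant\kappa|a_0|$.

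For types (a) and (b), the last term in \eqref{eq:wall} is at most $\kappa$. If $a_0\neq0$, then
\[
 S^2\leqslant\kappa^2a_0^2+\kappa^2<(\kappa|a_0|+1)^2,
\]
and again $S\leqslant\kappa|a_0|$, because $S$ is an integer. If $a_0=0$ and the type is (a), the wall is one of the hyperplanes $t_j=0$. If $a_0=0$ and the type is (b), then $u=\frac12(h_1+h_2\pm e_i\pm e_j)$. This vector is not in $\Lambda_-$, so the case does not occur.
\end{proof}

We can now identify $E$ with this component. We use Blekherman's theorem that a positive form on the boundary of $\Sos$ is a sum of $n$ squares \cite{Blekherman}.

\begin{theorem}\label{thm:chamber}
A form $f\in\cP$ fails to be a sum of squares if and only if $[\omega_-]\in\Delta$ for some frame.
\end{theorem}
\begin{proof}
\textit{Forms in $E$ have periods in $\Delta$.}
Let $V$ be the component of $\interior E$ containing $f$. By Proposition~\ref{prop:nodal} and Lemma~\ref{lem:codim}, $V\cap\cP$ contains forms arbitrarily close to a ten-nodal form. By Lemma~\ref{lem:vanishing}, one of them, say $f_0$, has a frame with $|t_j|<1/10$ for all $j$. No $t_j$ vanishes, since $t_j=0$ is a wall of type (a). After changing the signs of some $e_j$, the point $[\omega_-]$ of $f_0$ lies in $\Delta$.

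Join $f_0$ to $f$ by a path in $V\cap\cP$, and transport the frame along it. No form on the path is singular or a sum of squares, so $[\omega_-]$ never meets a wall. By Lemma~\ref{lem:chamber} it stays in $\Delta$.

\textit{Forms with periods in $\Delta$ lie in $E$.}
By \eqref{eq:transitive} we may fix one frame of $\Lambda$. Put
\[
 W_\Delta=W\cap(\HH^9\times\Delta).
\]
Since $\Delta$ meets no wall of type (c), Blekherman's theorem shows that no marked form over $W_\Delta$ lies on the boundary of $\Sos$. By Proposition~\ref{prop:torelli}, $W_\Delta$ is therefore the disjoint union of two open sets, one coming from $\interior\Sos$ and one from $E$. The second is nonempty by the first part of the proof. It suffices to show that any two components of $W_\Delta$ differ by an element of $\Gamma$, because such an element only changes the marking.

Write $u\in\cB$ as $u=u_++u_M+\lambda h$, with $u_+\in\Lambda_+\otimes\R$ and $u_M\in M\otimes\R$. The locus removed from $\HH^9\times\HH^{10}$ on account of $u$ is given by $u_+\cdot x=u_M\cdot y=0$. If $u_+$ and $u_M$ are both nonzero, it is empty or has codimension two. If $u_+=0$, then $u$ is of type (a) or (b), and the locus misses $\HH^9\times\Delta$.

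Suppose finally that $u_M=0$. By (N1), $\Lambda_+$ has no vector of square $-2$. Hence $n=4$ and $u=\frac12(h+\rho)$, where $\rho=u+\sigma u\in\Lambda_+$ has square $-4$. Put $u'=h-u$. Then $u^2=u'^2=0$ and $u\cdot u'=2$, so
\[
 \iota(z)=-z+(z\cdot u')\,u+(z\cdot u)\,u'
\]
is an isometry of $\Lambda$ that acts by $1$ on the span of $h$ and $\rho$, and by $-1$ on its orthogonal complement. It fixes $h$ and commutes with $\sigma$, so $\iota\in\Gamma$. It acts trivially on $\HH^{10}$, and on $\HH^9$ it is the reflection in the hyperplane $\rho^\perp$.

These hyperplanes form a locally finite $\Gamma$-invariant arrangement in $\HH^9$, which is empty for $n=3$. The reflections $\iota$ generate a group that acts transitively on its chambers. For each chamber $K$, the set $W\cap(K\times\Delta)$ is obtained from a connected manifold by removing a locally finite union of closed submanifolds of codimension two, so it is connected. These sets are the components of $W_\Delta$, and the claim follows.
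\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $f$ is not a sum of squares, choose a frame as in Theorem~\ref{thm:chamber}. After changing all signs if necessary and reordering, we have $p_0>0$ and $p_1\geqslant\cdots\geqslant p_{10}$. The inequalities defining $\Delta$ then imply \eqref{eq:reduced}. So the frame is reduced, and \eqref{eq:criterion} fails. Conversely, suppose that \eqref{eq:criterion} fails for a reduced frame. Since $[\omega_-]$ avoids the walls of types (a) and (b), we have $p_{10}>0$ and $p_0>\kappa p_1$. Thus $[\omega_-]\in\Delta$, and $f$ is not a sum of squares. This proves (i).

If equality holds in \eqref{eq:criterion}, then $f\in\Sos$ and $[\omega_-]$ lies in the closure of $\Delta$. The period map is open, so $f$ is a limit of forms in $E$. Conversely, a form of $\cP$ on the boundary of $\Sos$ satisfies \eqref{eq:criterion} and is a limit of forms that violate it. Continuity of the period vector gives equality. This proves (ii).

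By Lemma~\ref{lem:lattice} and \eqref{eq:wall}, the classes of type (c) are exactly the vectors $\frac12(dh+\sum a_je_j)$ with all $a_j$ odd and $a_1^2+\cdots+a_{10}^2=\kappa a_0^2+10-\kappa$. So (iii) follows from Proposition~\ref{prop:nsquares}.
\end{proof}

\section{Hyperbolic volume}

We now translate the criterion into the geometry of the quotient. Fix a frame of $\Lambda$, and let $C\subseteq\HH^{10}$ be the polyhedron \eqref{eq:reduced}.

Let $\Gamma'\subseteq\Gamma$ be the subgroup acting trivially on $\HH^{10}$. It contains every isometry of $\Lambda_+$ that acts trivially on the discriminant group, extended by the identity of $\Lambda_-$. It therefore has a fundamental domain $C'\subseteq\HH^9$ of finite volume. By \eqref{eq:transitive}, $\Gamma/\Gamma'$ is the full isometry group of $M$ modulo $\pm1$. Hence $C'\times C$ is a fundamental domain for $\Gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
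In the coordinates $t_j$, the polytope $\Pi$ is given by $|t_j|<1/\kappa$ and $\sum|t_j|<1$. The walls $t_j=0$ cut it into the polytopes $\Delta$ of the $2^{10}$ frames $(e_0,\pm e_1,\ldots,\pm e_{10})$. Thus (i) follows from Theorem~\ref{thm:chamber} and \eqref{eq:transitive}.

A vector as in (ii) defines an interior point $[y]$ of $C$. A wall of type (a) or (b) is orthogonal to a vector of $M$ of square $-2$ or $-4$. All products in $M$ are even, so the wall is the mirror of a reflection of $M$ and does not contain $[y]$. Choose $[x]\in\HH^9$ orthogonal to no nonzero vector of $\Lambda_+$. Then $([x],[y])\in W$, and Proposition~\ref{prop:torelli} gives a form whose period vector is a positive multiple of the given one. Rescaling the form removes the factor.

For (iii), let $n=3$. By the preceding description of a fundamental domain, the required fraction is $\vol(\Delta\cap C)/\vol(C)$, and $\vol(\Delta\cap C)=\vol(\Delta)/10!$. The formula of Ratcliffe and Tschantz for the covolume of the integral Lorentz group \cite{RT} gives
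\[
 \vol(C)=(2^5+1)\,\frac{\pi^5}{10!}\,\prod_{j=1}^5|B_{2j}|=\frac{\pi^5}{90720\cdot10!},
\]
where the $B_{2j}$ are Bernoulli numbers. The volume density in the Klein ball is $(1-\|t\|^2)^{-11/2}$, and $\Delta$ is the standard simplex. Expand the density in its binomial series, whose terms are positive, and use $\int_\Delta t^\alpha\,dt=\alpha!/(10+|\alpha|)!$. Since $(2j)!/j!=2^j(2j-1)!!$, this gives
\[
 \vol(\Delta)=\sum_{k\geqslant0}\frac{11\cdot13\cdots(9+2k)}{(10+2k)!}\,b_k
 =\frac1{10!}\sum_{k\geqslant0}\frac{b_k}{12\cdot14\cdots(10+2k)}.
\]
The formula in (iii) follows from $10!=40\cdot90720$. The sequence $b_k$ begins $1,10,75,540,4095$, and numerically the last sum is about $2.63$.
\end{proof}

\section{Quadratic multipliers and quartics on quadrics}

From now on $n=4$. The multiplier in Theorem~\ref{thm:multiplier} comes from a quaternionic line bundle on a ten-nodal quartic. The divisibility of $h+\sum e_j$ by two that we use is the known lattice condition for quartic symmetroids \cite{DI}, and the connection of symmetroids with extreme nonnegative quartics goes back to \cite{BHORS}. The remainder map shows that one such quartic suffices for each $f$.

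\begin{proof}[Proof of Theorem~\ref{thm:multiplier}]
First let $r$ be ten-nodal, and let $X$ be the minimal resolution of the surface $r=0$. It is a K3 surface. The exceptional curves are conics without real points, so conjugation lifts to a fixed-point-free involution of $X$. The classes $e_1,\ldots,e_{10}$ of these curves and the nef hyperplane class $h$ satisfy the hypotheses of Lemma~\ref{lem:lattice}(ii). Hence
\[
 u=\tfrac12(3h-e_1-\cdots-e_{10})\in\Lambda_-\setminus N.
\]
This class is algebraic, with $u^2=4$ and $u\cdot h=6$, so it is effective. So is $3h-u=u+\sum e_j$. Since the quartic surface is normal, the real sections of $\cO_X(3)$ are the real cubic forms. Lemma~\ref{lem:four} gives real cubics $s_1,\ldots,s_4$, not all zero, with
\[
 s_1^2+\cdots+s_4^2=qr
\]
for a real quadratic form $q$. This form is nonzero and nonnegative, and so it is a sum of squares.

By Proposition~\ref{prop:nodal}, a dense set of forms in $\interior E$ can be written as $f=r+s$, with $r$ ten-nodal and $s\in\Sos$. For these, $qf=qr+qs$ is a sum of squares. For $f\in\Sos$ any nonzero nonnegative $q$ works. The theorem thus holds on a dense subset of $\Pos$. Nonnegative quadratic forms of trace one form a compact set, and the cone of sums of squares of cubics is closed, so it holds on all of $\Pos$.
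\end{proof}

In particular, $f$ is a sum of squares of rational functions with the common denominator $q$. This degree is optimal for $f\in E$: if $\ell$ is linear and $\ell^2f$ is a sum of squares, then $\ell$ divides each of the squared forms, and $f\in\Sos$.

Finally, the criterion extends to quadric surfaces. Let $Q$ be a nondegenerate indefinite quadratic form in four variables. Let $g$ be a quartic that is positive on the real points of the projective quadric $Q=0$ and meets the complex quadric transversally. Then
\[
 X_0=\{Q=0,\ w^2+g=0\}\subseteq\mathbb P(1,1,1,1,2)
\]
is a K3 surface without real points. For any real quartic $g'$ it lies in the family
\[
 X_t=\{Q=tw,\ w^2+g+t^2g'=0\},
\]
which is smooth and has no real points for small real $t$. For such $t\neq0$, eliminating $w$ identifies $X_t$ with the surface of $f_t=Q^2+t^2g+t^4g'\in\cP$. Thus $X_0$ has frames. Using a nonzero holomorphic two-form defined over $\R$, we obtain its period vector, up to a positive factor, as the limit of the suitably scaled period vectors of $f_t$.

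\begin{corollary}\label{cor:quadric}
The quartic $g$ is a sum of squares modulo $Q$ if and only if the period vector of $X_0$ satisfies \eqref{eq:criterion}.
\end{corollary}
\begin{proof}
Suppose that $g=s+Qb$ with $s\in\Sos$, and take $g'=b^2/4$. Then $f_t=(Q+t^2b/2)^2+t^2s$ is a sum of squares, and \eqref{eq:criterion} passes to the limit.

Suppose that $g$ is not a sum of squares modulo $Q$, and take $g'=0$. Then $f_t\in E$ for small $t\neq0$, so $p_0\geqslant p_1+\cdots+p_{10}$ on $X_0$. Assume that equality holds. The class $u$ in \eqref{eq:facet} is then algebraic on $X_0$, and $u$ and $2h-u$ are effective. Lemma~\ref{lem:four} gives a nontrivial relation $\sum(q_i+\lambda_iw)^2=0$ with real quadratic forms $q_i$ and $\lambda\in\R^4$. Hence $\sum q_i^2\equiv\|\lambda\|^2g$ modulo $Q$. If $\lambda=0$, all $q_i$ vanish on the real quadric and are multiples of $Q$, which makes the relation trivial. So $\lambda\neq0$, and $g$ is a sum of squares modulo $Q$, a contradiction.
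\end{proof}

For $Q$ of signature $(3,1)$, the corollary decides which generic positive polynomials of degree four on the sphere $S^2$ are sums of squares of quadratic polynomials. For signature $(2,2)$, it decides which generic positive forms of bidegree $(4,4)$ in two pairs of variables are sums of squares.

\section*{Declaration on the use of generative AI}
This paper, including its proofs, was written by an AI system.

\end{document}
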